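# Chern Numbers of Almost Kähler Einstein Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Miyaoka–Yau inequality for compact almost Kähler Einstein manifolds of every dimension, with a remainder that bounds the Nijenhuis tensor. Equality holds only for complex space forms. This confirms the Goldberg conjecture on complex hyperbolic manifolds with their standard first Chern class, and gives a new obstruction to compatible Einstein metrics. The same results hold for K-contact $\eta$-Einstein manifolds.

## 1. Introduction

Goldberg [Gol] conjectured that a compact almost Kähler Einstein manifold is Kähler. Sekigawa [Sek] proved this when the scalar curvature is nonnegative. Boyer and Galicki [BG] transferred his theorem to odd dimensions: a compact K-contact manifold with $\mathrm{Ric}=ag+b\,\eta\otimes\eta$ is Sasakian if $a\ge -2$, and in particular if it is Einstein. For negative scalar curvature, and for $a<-2$, the problem is open (see [AD, Fo]). It cannot be settled locally, since there are noncompact counterexamples [NP, ADM1].

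A compact Kähler–Einstein manifold satisfies the inequality $\bigl(2(n+1)c_2-nc_1^2\bigr)\cdot[\omega]^{n-2}\ge0$ of Chen–Ogiue and Yau [CO, Yau], and equality characterizes complex space forms. The Goldberg conjecture therefore predicts the same for almost Kähler Einstein manifolds. We prove this prediction, and we show that the Chern number also bounds the failure of integrability.

**Theorem A:** *Let $(M,g,J,\omega)$ be a compact connected almost Kähler Einstein manifold of real dimension $2n\ge4$. Then*
$$\frac{4\pi^2}{(n-2)!}\,\bigl(2(n+1)c_2-nc_1^2\bigr)\cdot[\omega]^{n-2}\ \ge\ \frac1{192}\int_M|\nabla J|^4\,dv .$$
*The left side is zero if and only if $(M,g,J)$ is Kähler with constant holomorphic sectional curvature.*

The left side depends only on the symplectic manifold $(M,\omega)$. When it is at most zero, the Goldberg conjecture holds for $(M,\omega)$, with no hypothesis on the sign of the scalar curvature. The main case is the following.

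**Corollary B:** *Let $X$ be a compact complex hyperbolic manifold of complex dimension $n\ge2$. Let $(M,\omega)$ be a symplectic manifold, and let $h:M\to X$ be a homeomorphism with $c_1(M,\omega)=h^*c_1(X)$ in real cohomology. Then every Einstein metric compatible with $\omega$ is Kähler, and for such a metric $h$ is homotopic to a biholomorphic homothety.*

This applies to every symplectic form on $X$ that is deformation equivalent to the Kähler form. In Section 7 we also exhibit compact symplectic manifolds on which $c_1$ is a negative multiple of $[\omega]$, but which violate the inequality. In Section 8 we prove the K-contact version, which covers the range $a<-2$.

For $n=2$ the inequality $c_1^2\le 3c_2$ and its equality case are known. LeBrun [LeB1] obtained them from Seiberg–Witten theory, and [LeB2, §2] treats the almost Kähler case by a curvature identity. In higher dimensions the closest work is that of Drăghici [Dr]. He used Sekigawa's integral formula to restrict the numbers $c_1^k\cdot[\omega]^{n-k}$ for $k\le2$. To our knowledge Theorem A and Corollary B are new for all $n\ge3$. They do not settle the Goldberg conjecture, which remains open when the Chern number in Theorem A is positive.

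The proof also rests on Sekigawa's formula. When $J$ is not integrable, the Chern–Weil integrand for $2(n+1)c_2-nc_1^2$ contains negative terms. We add exactly $n$ times Sekigawa's integrand. This cancels both the Einstein constant and the skew part of the $*$-Ricci tensor. What remains is a sum of squares and a quartic polynomial in $\nabla J$, and the quartic is positive because $\omega$ is closed.

## 2. Some Almost Kähler Geometry

Let $(M,g,J)$ be an almost Hermitian manifold of dimension $2n\ge4$ whose form $\omega=g(J\cdot,\cdot)$ is closed. Let $\nabla$ be the Levi-Civita connection. We extend all tensors complex multilinearly.

Choose a local frame $Z_1,\dots,Z_n$ of $T^{1,0}M$ with $g(Z_\alpha,\bar Z_\beta)=\delta_{\alpha\beta}$, and let $\theta^\alpha$ be the dual coframe. Then $\omega=i\,\theta^\alpha\wedge\bar\theta^\alpha$ and $dv=\omega^n/n!$. A subscript $\alpha$ means evaluation on $Z_\alpha$, and $\bar\alpha$ means evaluation on $\bar Z_\alpha$. Repeated indices are summed. For an array of components $T$, we write $|T|^2$ for the sum of their squared moduli over all values of the indices.

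Write
$$\nabla Z_\beta=A^\alpha_\beta\,Z_\alpha+\kappa_{\alpha\beta}\,\bar Z_\alpha .$$
The matrix of 1-forms $A$ is skew-Hermitian, and $\kappa$ is skew-symmetric. We have $(\nabla J)Z_\beta=2i\kappa_{\alpha\beta}\bar Z_\alpha$. The $(2,1)$ part of the equation $d\omega=0$ says that $\kappa_{\alpha\beta}$ has type $(1,0)$. Put $\kappa_{\alpha\beta}=N_{\gamma\alpha\beta}\theta^\gamma$. Skew-symmetry and the $(3,0)$ part of $d\omega=0$ give
$$N_{\gamma\alpha\beta}=-N_{\gamma\beta\alpha},\qquad N_{\gamma\alpha\beta}+N_{\alpha\beta\gamma}+N_{\beta\gamma\alpha}=0. \tag{2.1}$$
Up to a constant, $N$ is the Nijenhuis tensor. Define
$$u=|N|^2,\qquad \varphi_{\alpha\bar\beta}=N_{\alpha\mu\nu}\overline{N_{\beta\mu\nu}},\qquad \psi_{\alpha\bar\beta}=N_{\mu\alpha\nu}\overline{N_{\mu\beta\nu}} .$$
The Hermitian matrices $\varphi$ and $\psi$ are positive semidefinite, and each has trace $u$. Also
$$|\nabla J|^2=\sum_{i,j}|(\nabla_{e_i}J)e_j|^2=8u, \tag{2.2}$$
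where $e_i$ is a real orthonormal frame. We write $\langle\varphi,\psi\rangle=\operatorname{tr}(\varphi\psi)$.

**Lemma 2.3:** *At every point,*
$$|\psi|^2\le\tfrac12u^2,\qquad 4\langle\varphi,\psi\rangle\ge|\varphi|^2\ge u^2/n .$$
*If $n=2$, then $\psi=\frac u2 I$ and $|\varphi|^2=u^2$.*

**Proof:** In any unitary frame $N_{\mu11}=0$, so
$$u\ge\sum_{\mu,\nu}\bigl(|N_{\mu1\nu}|^2+|N_{\mu\nu1}|^2\bigr)=2\psi_{1\bar1}.$$
Hence $\psi\le\frac u2I$, which gives the first inequality. By (2.1),
$$\varphi_{1\bar1}=\sum_{\mu,\nu}|N_{\mu\nu1}+N_{\nu1\mu}|^2\le4\psi_{1\bar1}.$$
Thus $4\psi-\varphi$ is positive semidefinite, and $\langle\varphi,4\psi-\varphi\rangle\ge0$. The bound $|\varphi|^2\ge u^2/n$ is the Cauchy–Schwarz inequality. If $n=2$, then $N_{\gamma\alpha\beta}=N_{\gamma12}\,\epsilon_{\alpha\beta}$. So $\psi$ is scalar and $\varphi$ has rank at most one. ∎

Let $D$ be the Hermitian connection defined by $DZ_\beta=A^\alpha_\beta Z_\alpha$. Then
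$$\nabla_{\bar Z_\gamma}Z_\beta=D_{\bar Z_\gamma}Z_\beta,\qquad \nabla_{Z_\gamma}Z_\beta=D_{Z_\gamma}Z_\beta+N_{\gamma\mu\beta}\bar Z_\mu , \tag{2.4}$$
together with the conjugate equations. By (2.1), the torsion $T$ of $D$ satisfies
$$T(Z_\gamma,\bar Z_\delta)=0,\qquad T(Z_\gamma,Z_\delta)=-N_{\mu\gamma\delta}\bar Z_\mu . \tag{2.5}$$
It also follows from (2.4) that the Riemannian divergence can be computed with $D$:
$$\operatorname{div}(V_\gamma\bar Z_\gamma)=D_{\bar\gamma}V_\gamma,\qquad \operatorname{div}(V_{\bar\gamma}Z_\gamma)=D_\gamma V_{\bar\gamma}. \tag{2.6}$$

## 3. The Curvature Tensor

We use the convention $R(X,Y,U,V)=g(R_{XY}V,U)$, where $R_{XY}=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. Thus $\mathrm{Ric}(X,Y)=\sum_iR(X,e_i,Y,e_i)$. Write
$$RZ_\beta=\Omega^\alpha_\beta Z_\alpha+F_{\alpha\beta}\bar Z_\alpha ,$$
so that $\Omega^\alpha_\beta=R(\cdot,\cdot,\bar Z_\alpha,Z_\beta)$ and $F_{\alpha\beta}=R(\cdot,\cdot,Z_\alpha,Z_\beta)$. Let $\Theta$ be the curvature matrix of $D$. The structure equations are
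$$\Omega^\alpha_\beta=\Theta^\alpha_\beta+\bar\kappa_{\alpha\mu}\wedge\kappa_{\mu\beta}, \tag{3.1}$$
$$F(X,Y)=(D_X\kappa)(Y)-(D_Y\kappa)(X)+\kappa(T(X,Y)).$$
Separating the second equation by type and using (2.5), we obtain
$$\begin{aligned}
R_{\gamma\delta\alpha\beta}&=D_\gamma N_{\delta\alpha\beta}-D_\delta N_{\gamma\alpha\beta},\\
R_{\gamma\bar\delta\alpha\beta}&=-D_{\bar\delta}N_{\gamma\alpha\beta},\\
R_{\bar\gamma\bar\delta\alpha\beta}&=-N_{\mu\alpha\beta}\overline{N_{\mu\gamma\delta}} .
\end{aligned}\tag{3.2}$$
The last of these is Gray's identity [Gra]. We name the following components:
$$W_{\gamma\delta\alpha\beta}=R_{\gamma\delta\alpha\beta},\qquad r_{\alpha\beta}=R_{\gamma\bar\gamma\alpha\beta}=-D_{\bar\gamma}N_{\gamma\alpha\beta},$$
$$H_{\alpha\bar\beta\gamma\bar\delta}=-R_{\alpha\bar\beta\gamma\bar\delta},\qquad \sigma_{\alpha\bar\beta}=H_{\alpha\bar\beta\mu\bar\mu},$$
$$G_{\alpha\gamma\bar\beta\bar\delta}=-R_{\alpha\gamma\bar\beta\bar\delta}=N_{\mu\alpha\gamma}\overline{N_{\mu\beta\delta}} .$$
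Up to constants, $\sigma$ and $r$ are the $(1,1)$ and $(2,0)$ parts of the $*$-Ricci form. From the last formula,
$$|G|^2=|\varphi|^2,\qquad G_{\alpha\mu\bar\beta\bar\mu}=\psi_{\alpha\bar\beta}.$$

The first Bianchi identity gives $H_{\alpha\bar\beta\gamma\bar\delta}-H_{\gamma\bar\beta\alpha\bar\delta}=G_{\alpha\gamma\bar\beta\bar\delta}$. Hence
$$H_{\alpha\bar\beta\gamma\bar\delta}=K_{\alpha\bar\beta\gamma\bar\delta}+\tfrac12G_{\alpha\gamma\bar\beta\bar\delta}, \tag{3.3}$$
where $K$ is the symmetrization of $H$ in $\alpha,\gamma$. The two summands are orthogonal, and $K$ has all the symmetries of a Kähler curvature tensor.

Put $K_{\alpha\bar\beta}=K_{\alpha\bar\beta\mu\bar\mu}$. Let $k$ be the trace of this matrix and $K^0$ its trace-free part. The usual orthogonal decomposition is
$$\begin{aligned}
K_{\alpha\bar\beta\gamma\bar\delta}=B_{\alpha\bar\beta\gamma\bar\delta}&+\frac{K^0_{\alpha\bar\beta}\delta_{\gamma\delta}+K^0_{\gamma\bar\delta}\delta_{\alpha\beta}+K^0_{\alpha\bar\delta}\delta_{\gamma\beta}+K^0_{\gamma\bar\beta}\delta_{\alpha\delta}}{n+2}\\
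&+\frac{k\,(\delta_{\alpha\beta}\delta_{\gamma\delta}+\delta_{\alpha\delta}\delta_{\gamma\beta})}{n(n+1)},
\end{aligned}\tag{3.4}$$
with $B$ totally trace-free. When $J$ is integrable, $B$ is the Bochner tensor.

**Proposition 3.5:** *Suppose that $\mathrm{Ric}=\lambda g$, and put $\psi_0=\psi-\frac unI$. Then $\sigma=\lambda I+2\psi$, and*
$$|H|^2=|B|^2+\frac{9}{n+2}|\psi_0|^2+\frac{2}{n(n+1)}\Bigl(n\lambda+\frac32u\Bigr)^2+\frac14|\varphi|^2 .$$

**Proof:** By (3.3),
$$\lambda\delta_{\alpha\beta}=R_{\alpha\mu\bar\beta\bar\mu}+R_{\alpha\bar\mu\bar\beta\mu}=-\psi_{\alpha\bar\beta}+H_{\alpha\bar\mu\mu\bar\beta}=K_{\alpha\bar\beta}-\tfrac32\psi_{\alpha\bar\beta}.$$
So $K^0=\frac32\psi_0$ and $k=n\lambda+\frac32u$. Moreover $\sigma_{\alpha\bar\beta}=K_{\alpha\bar\beta}+\frac12\psi_{\alpha\bar\beta}$, which gives the first claim. Finally, (3.3) and (3.4) give
$$|H|^2=|B|^2+\frac4{n+2}|K^0|^2+\frac{2k^2}{n(n+1)}+\frac14|G|^2 .\qquad∎$$

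## 4. Sekigawa's Formula

The next identity is due to Sekigawa [Sek] in integrated form, and to Apostolov, Drăghici and Moroianu [ADM1] in pointwise form. Our argument depends on its exact coefficients, so we prove it in the present notation.

**Proposition 4.1:** *Suppose that $\mathrm{Ric}=\lambda g$, and put*
$$S=|W|^2+|r|^2+|\varphi|^2+4|\psi|^2+2\lambda u .$$
*Then $S=\operatorname{div}V$, where $V$ is the real part of the globally defined vector field*
$$2W_{\gamma\delta\alpha\beta}\overline{N_{\delta\alpha\beta}}\,\bar Z_\gamma-r_{\alpha\beta}\overline{N_{\delta\alpha\beta}}\,Z_\delta .$$

**Proof:** The curvature tensor of an Einstein metric is divergence free, so
$$(\nabla_{\bar\gamma}R)_{\gamma\delta\alpha\beta}+(\nabla_\gamma R)_{\bar\gamma\delta\alpha\beta}=0 .$$
The second Bianchi identity gives
$$(\nabla_{\bar\gamma}R)_{\gamma\delta\alpha\beta}-(\nabla_\gamma R)_{\bar\gamma\delta\alpha\beta}=(\nabla_\delta R)_{\gamma\bar\gamma\alpha\beta}.$$
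Add these two equations and pass from $\nabla$ to $D$ by (2.4). No correction arises on the left, since $\nabla_{\bar Z}$ and $D_{\bar Z}$ agree on $T^{1,0}M$. Thus
$$2D_{\bar\gamma}W_{\gamma\delta\alpha\beta}=D_\delta r_{\alpha\beta}-N_{\delta\mu\gamma}R_{\bar\mu\bar\gamma\alpha\beta}-N_{\delta\mu\alpha}R_{\gamma\bar\gamma\bar\mu\beta}-N_{\delta\mu\beta}R_{\gamma\bar\gamma\alpha\bar\mu}.$$
By (3.2) and the definition of $\sigma$, this is
$$2D_{\bar\gamma}W_{\gamma\delta\alpha\beta}=D_\delta r_{\alpha\beta}+\varphi_{\delta\bar\nu}N_{\nu\alpha\beta}+\sigma_{\beta\bar\mu}N_{\delta\alpha\mu}+\sigma_{\alpha\bar\mu}N_{\delta\mu\beta}. \tag{4.2}$$

Contract (4.2) with $\overline{N_{\delta\alpha\beta}}$. By Proposition 3.5, the last three terms contribute
$$|\varphi|^2+2\langle\sigma,\psi\rangle=|\varphi|^2+2\lambda u+4|\psi|^2 .$$
For the two derivative terms, (3.2) gives
$$\begin{aligned}
2\overline{N_{\delta\alpha\beta}}\,D_{\bar\gamma}W_{\gamma\delta\alpha\beta}&=2D_{\bar\gamma}\bigl(W_{\gamma\delta\alpha\beta}\overline{N_{\delta\alpha\beta}}\bigr)-|W|^2,\\
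\overline{N_{\delta\alpha\beta}}\,D_\delta r_{\alpha\beta}&=D_\delta\bigl(r_{\alpha\beta}\overline{N_{\delta\alpha\beta}}\bigr)+|r|^2 .
\end{aligned}$$
Now apply (2.6) and take real parts. ∎

If $M$ is compact and $\lambda\ge0$, integration gives $\varphi=0$, which is Sekigawa's theorem. For $\lambda<0$ the function $S$ has no sign.

## 5. The Chern–Weil Forms

For a complex 2-form $\zeta$ we have
$$\zeta\wedge\bar\zeta\wedge\frac{\omega^{n-2}}{(n-2)!}=\Bigl(\Bigl|\sum_\gamma\zeta_{\gamma\bar\gamma}\Bigr|^2-\sum_{\gamma,\delta}|\zeta_{\gamma\bar\delta}|^2+\frac12\sum_{\gamma,\delta}|\zeta_{\gamma\delta}|^2+\frac12\sum_{\gamma,\delta}|\zeta_{\bar\gamma\bar\delta}|^2\Bigr)dv. \tag{5.1}$$
We represent $c_1$ by the connection $D$, and $p_1=c_1^2-2c_2$ by the connection $\nabla$. Thus $c_1(D)=\frac i{2\pi}\Theta^\alpha_\alpha$ and $p_1(\nabla)=-\frac1{8\pi^2}\operatorname{tr}(R\wedge R)$. Define functions $C$ and $P$ by
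$$4\pi^2c_1(D)^2\wedge\frac{\omega^{n-2}}{(n-2)!}=C\,dv,\qquad 4\pi^2p_1(\nabla)\wedge\frac{\omega^{n-2}}{(n-2)!}=P\,dv .$$

**Proposition 5.2:** *If $\mathrm{Ric}=\lambda g$, then*
$$C=n(n-1)\lambda^2+2(n-1)\lambda u+u^2-|2\psi-\varphi|^2+|r|^2,$$
$$\begin{aligned}
(n+1)P={}&n(n-1)\lambda^2+(4n-2)\lambda u-\frac{9}{2n}u^2\\
&+(n+1)\Bigl(4|\psi|^2+\frac14|\varphi|^2+|r|^2+\frac12|W|^2-|B|^2-\frac9{n+2}|\psi_0|^2\Bigr).
\end{aligned}$$

**Proof:** By (3.1), the purely imaginary form $\zeta=\Theta^\alpha_\alpha$ equals $\Omega^\alpha_\alpha-\varphi_{\gamma\bar\delta}\,\theta^\gamma\wedge\bar\theta^\delta$. Its components are
$$\zeta_{\gamma\bar\delta}=(\lambda I+2\psi-\varphi)_{\gamma\bar\delta},\qquad \zeta_{\gamma\delta}=-r_{\gamma\delta},\qquad \zeta_{\bar\gamma\bar\delta}=\overline{r_{\gamma\delta}} .$$
Since $4\pi^2c_1(D)^2=\zeta\wedge\bar\zeta$, formula (5.1) gives
$$C=(n\lambda+u)^2-|\lambda I+2\psi-\varphi|^2+|r|^2 .$$
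This is the first assertion.

Next, $\Omega$ is skew-Hermitian and $F$ is skew-symmetric. Taking the trace on $TM\otimes\mathbb C$ therefore gives
$$4\pi^2p_1(\nabla)=\sum_{\alpha,\beta}\Omega^\alpha_\beta\wedge\overline{\Omega^\alpha_\beta}+\sum_{\alpha,\beta}F_{\alpha\beta}\wedge\overline{F_{\alpha\beta}} .$$
Let $m=\sum|R_{\gamma\delta\bar\alpha\beta}|^2$. By conjugation and the pair symmetry of $R$, we also have
$$m=\sum|R_{\bar\gamma\bar\delta\bar\alpha\beta}|^2=\sum|R_{\gamma\bar\delta\alpha\beta}|^2 .$$
By (5.1), the first sum contributes $|\sigma|^2-|H|^2+m$ to $P$. The second contributes $|r|^2-m+\frac12|W|^2+\frac12|G|^2$. Hence
$$P=|\sigma|^2-|H|^2+|r|^2+\tfrac12|W|^2+\tfrac12|\varphi|^2 .$$
Substitute $|\sigma|^2=n\lambda^2+4\lambda u+4|\psi|^2$ and the value of $|H|^2$ from Proposition 3.5. ∎

## 6. The Proof of Theorem A

We first prove a pointwise statement, which will also be used in Section 8.

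**Proposition 6.1:** *On any almost Kähler Einstein manifold of dimension $2n\ge4$,*
$$C-(n+1)P+nS\ \ge\ (n+1)|B|^2+\frac{n-1}2|W|^2+\frac13u^2 .$$

**Proof:** By Proposition 5.2, the terms of $C-(n+1)P$ that involve $\lambda$ or $r$ are $-2n\lambda u-n|r|^2$. Both are cancelled by $nS$. Collecting the other terms, we get
$$C-(n+1)P+nS=(n+1)|B|^2+\frac{n-1}2|W|^2+q,$$
where
$$q=\Bigl(1+\frac9{2n}\Bigr)u^2-|2\psi-\varphi|^2-4|\psi|^2+\frac{3n-1}4|\varphi|^2+\frac{9(n+1)}{n+2}|\psi_0|^2 .$$
Expand the square and use $|\psi_0|^2=|\psi|^2-u^2/n$. This gives
$$q=\frac{2n-5}{2(n+2)}u^2+\frac{n-7}{n+2}|\psi|^2+4\langle\varphi,\psi\rangle+\frac{3n-5}4|\varphi|^2. \tag{6.2}$$
It remains to show that $q\ge u^2/3$.

If $n=2$, Lemma 2.3 determines every term, and
$$q=\bigl(-\tfrac18-\tfrac58+2+\tfrac14\bigr)u^2=\tfrac32u^2 .$$

If $n\ge3$, Lemma 2.3 bounds the sum of the last two terms of (6.2) from below:
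$$4\langle\varphi,\psi\rangle+\frac{3n-5}4|\varphi|^2\ge\frac{3n-1}4|\varphi|^2\ge\frac{3n-1}{4n}u^2\ge\frac23u^2 .$$
For $n\ge7$ the first two terms of (6.2) are nonnegative. For $3\le n\le 6$ we use $|\psi|^2\le u^2/2$, which shows that their sum is at least
$$\frac{3(n-4)}{2(n+2)}u^2\ge-\frac3{10}u^2 .$$
In both cases $q\ge\frac{11}{30}u^2$. ∎

**Proof of Theorem A:** Since $p_1=c_1^2-2c_2$, we have
$$2(n+1)c_2-nc_1^2=c_1^2-(n+1)p_1 .$$
So the left side in Theorem A is $\int_M\bigl(C-(n+1)P\bigr)dv$. By Proposition 4.1, $\int_MS\,dv=0$. Integrating Proposition 6.1 and using (2.2), we obtain
$$\frac{4\pi^2}{(n-2)!}\bigl(2(n+1)c_2-nc_1^2\bigr)\cdot[\omega]^{n-2}\ge\int_M\Bigl((n+1)|B|^2+\frac1{192}|\nabla J|^4\Bigr)dv .$$
This proves the inequality.

If the left side is zero, then $\nabla J=0$ and $B=0$. The metric is then Kähler, $H=K$, and $K^0=\frac32\psi_0=0$. By (3.4) the holomorphic sectional curvature is constant. Conversely, on a complex space form $N$, $W$, $r$ and $B$ all vanish, so $C=(n+1)P$ by Proposition 5.2. ∎

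## 7. Ball Quotients and Twistor Spaces

**Proof of Corollary B:** The total Chern class of $X$ in real cohomology is $\bigl(1+\frac{c_1(X)}{n+1}\bigr)^{n+1}$. Hence $c_1(X)^2=(n+1)p_1(X)$. Rational Pontryagin classes are invariant under homeomorphisms [Nov], so
$$c_1(M,\omega)^2-(n+1)p_1(M)=0 \quad\text{in } H^4(M,\mathbb R).$$
By Theorem A, any compatible Einstein metric makes $M$ a complex space form. Its curvature is negative, because $\pi_1(M)\cong\pi_1(X)$ is not virtually abelian.

By Mostow rigidity [Mos], $h$ is homotopic to a homothety. A homothety between complex hyperbolic manifolds is holomorphic or antiholomorphic. The second case would give $c_1(M,\omega)=-h^*c_1(X)$, which is impossible since $c_1(X)\neq0$. ∎

In particular, under the hypotheses of Corollary B no compatible Einstein metric exists unless $M$ is diffeomorphic to $X$ and $[\omega]$ is a negative multiple of $c_1$.

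We now show that the inequality of Theorem A can fail for symplectic manifolds whose first Chern class is a negative multiple of the symplectic class. Let $m\ge2$, and let $\Gamma\subset Sp(m,1)$ be a torsion-free cocompact lattice; these exist by [Bo]. Put
$$\mathcal Z=\Gamma\backslash Sp(m,1)/\bigl(Sp(m)\times U(1)\bigr).$$
This is the twistor space of a compact quaternionic hyperbolic manifold. It has dimension $2n$ with $n=2m+1$. Its universal cover is an adjoint orbit, so $\mathcal Z$ carries the Kirillov–Kostant–Souriau form $\omega$. The almost Kähler geometry of such orbits is studied in [AP, DG].

**Proposition 7.1:** *The class $c_1(\mathcal Z,\omega)$ is a negative multiple of $[\omega]$. No Einstein metric is compatible with $\omega$, or with any symplectic form that has the same cohomology class and the same first Chern class.*

**Proof:** Let $z$ generate $\mathfrak u(1)\subset\mathfrak{sp}(1)$, with eigenvalues $\pm i$ on $\mathbb C^2$, and let $\beta$ be the Killing form of $\mathfrak{sp}(m,1)$. The tangent space at the base point is $\mathfrak p\oplus\mathfrak v$. Here $\mathfrak p$ is the noncompact part, and $\mathfrak v$ is the complement of $\mathfrak u(1)$ in $\mathfrak{sp}(1)$. The symplectic form is $\omega(X,Y)=\beta([z,X],Y)$.

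The form $\beta$ is positive on $\mathfrak p$ and negative on $\mathfrak v$. So a compatible almost complex structure is given by $J=\operatorname{ad}z$ on $\mathfrak p$ and $J=-\frac12\operatorname{ad}z$ on $\mathfrak v$. Let $E$ and $L$ be the complex bundles associated with the standard representations of $Sp(m)$ and $U(1)$. They have ranks $2m$ and $1$, and
$$T^{1,0}\mathcal Z=(E\otimes L)\oplus L^{-2}.$$

Put $x=c_1(L)$. The canonical connection on $L$ has curvature $-i\omega/\beta(z,z)$, so $2\pi x=[\omega]/\beta(z,z)$. This is a negative multiple of $[\omega]$.

The bundle $E\oplus L\oplus L^{-1}$ is flat, because it comes from a representation of $Sp(m,1)$. Hence $c_1(E)=0$ and $\mathrm{ch}_2(E)=-x^2$ in real cohomology. It follows that
$$c_1(\mathcal Z)=(2m-2)x,\qquad p_1(\mathcal Z)=2\,\mathrm{ch}_2(T^{1,0}\mathcal Z)=(2m+2)x^2 .$$
Therefore
$$c_1^2-(n+1)p_1=\bigl((2m-2)^2-(2m+2)^2\bigr)x^2=-16m\,x^2 .$$
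The product of this class with $[\omega]^{n-2}$ is negative, and Theorem A applies. ∎

**Remark 7.2:** After rescaling $\omega$ we have $c_1(\mathcal Z)=-[\omega]$. The numbers $c_1^k\cdot[\omega]^{n-k}$ are then in the same ratios as on a Kähler–Einstein manifold of negative scalar curvature. So no condition on these ratios can exclude $\mathcal Z$.

## 8. K-Contact $\eta$-Einstein Manifolds

Let $(M,\eta,\xi,\Phi,g)$ be a compact connected K-contact manifold of dimension $2n+1\ge5$. We normalize it so that $\omega=\frac12d\eta=g(\Phi\cdot,\cdot)$. The local quotients of the Reeb flow are almost Kähler manifolds, with almost complex structure $J$ induced by $\Phi$. If $\mathrm{Ric}=ag+b\,\eta\otimes\eta$ with constants $a$ and $b$, these quotients are Einstein with constant $\lambda=a+2$ [BG, §7].

The Chern forms of $D$ and the Pontryagin forms of $\nabla$ on the local quotients pull back to closed basic forms on $M$. Let $c_1^B$ and $c_2^B$ be the resulting basic Chern classes. They depend only on $\eta$, since the flow-invariant compatible complex structures on $\ker\eta$ form a connected space. Define
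$$\mu(\eta)=\frac{4\pi^2}{(n-2)!}\int_M\eta\wedge\bigl(2(n+1)c_2^B-n(c_1^B)^2\bigr)\wedge\omega^{n-2},$$
where $M$ is oriented by $dv_M=\eta\wedge\omega^n/n!$.

This number does not depend on the basic representatives. Indeed, a basic form of degree $2n+1$ vanishes. So for any basic $(2n-1)$-form $\tau$, Stokes' theorem gives
$$\int_M\eta\wedge d\tau=\int_Md\eta\wedge\tau=0. \tag{8.1}$$

**Theorem 8.2:** *If $g$ is $\eta$-Einstein, then*
$$\mu(\eta)\ge\frac1{192}\int_M|\nabla^TJ|^4\,dv_M,$$
*where $\nabla^T$ is the transverse Levi-Civita connection. Moreover, $\mu(\eta)=0$ if and only if the structure is Sasakian with constant $\Phi$-sectional curvature.*

**Proof:** The functions $C$, $P$ and $S$ of the local quotients define basic functions on $M$, and these satisfy Proposition 6.1. The transgression form between $D$ and $\nabla^T$ is basic. So (8.1) gives
$$\mu(\eta)=\int_M\bigl(C-(n+1)P\bigr)dv_M .$$
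By Proposition 4.1, $S\,\omega^n=d(\iota_V\omega^n)$, and $\iota_V\omega^n$ is a globally defined basic form. Hence $\int_MS\,dv_M=0$, again by (8.1). The inequality follows by integrating Proposition 6.1.

As in Section 6, $\mu(\eta)=0$ exactly when the local quotients are Kähler with constant holomorphic sectional curvature. A K-contact structure with integrable $J$ is Sasakian [BG, Proposition 3.5]. Its $\Phi$-sectional curvature equals the transverse holomorphic sectional curvature minus $3$. ∎

**Corollary 8.3:** *Suppose that a contact form $\eta$ on a compact connected manifold of dimension at least five admits a Sasakian metric of constant $\Phi$-sectional curvature. Then every K-contact $\eta$-Einstein metric associated with $\eta$ is Sasakian with constant $\Phi$-sectional curvature.*

**Proof:** The given Sasakian metric is $\eta$-Einstein, so $\mu(\eta)=0$ by Theorem 8.2. Now apply the same theorem to the second metric. ∎

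This applies to the standard contact forms on Seifert circle bundles over compact complex hyperbolic orbifolds. These lie in the range $a<-2$, where integrability was left open in [BG, Theorem 7.2].

**Remark 8.4:** For $a\ge-2$, the identity $\int_MS\,dv_M=0$ alone forces $N=0$. This recovers the integrability theorem of [BG] without approximating the Reeb field by quasi-regular ones. An earlier proof of the Einstein case that avoids this approximation, by working on the cone, is given in [ADM2].
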